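\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\bR{\mathbb{R}}
\def\vp{\varphi}
\def\ve{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Nonexistence of regular solutions of the stationary Navier-Stokes equations on nearly flat high dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On $\bR^n$ and on the torus, the stationary Navier-Stokes equations have regular solutions for large forces in every dimension. We show that a no-slip boundary can destroy this. For all large $n$ we construct a bounded domain that is smooth except at one point, near which it is a graph of slope $O(n^{-1/2})$. On this domain the Stokes system satisfies H\"older estimates, and small forces produce H\"older continuous flows. Yet for some smooth force the Navier-Stokes equations have no bounded solution.
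\end{abstract}

\section{Introduction and main results}

A steady viscous incompressible flow that fills a bounded domain $\Omega\subset\bR^n$ and sticks to its boundary satisfies
\begin{equation}\label{NS}
\left\{
\begin{aligned}
-\Delta u+(u\cdot\nabla)u+\nabla p&=f,\quad \dv u=0&&\mbox{in }\Omega,\\
u&=0&&\mbox{on }\partial\Omega.
\end{aligned}
\right.
\end{equation}
Here $u$ is the velocity, $p$ the pressure and $f$ a bounded force. A weak solution is a divergence-free $u\in H^1_0(\Omega)$ that satisfies the momentum equation when tested against divergence-free fields in $C_c^\infty(\Omega)$. It is a \emph{Leray solution} if also $\int|\nabla u|^2\le\int f\cdot u$. Leray solutions exist in every dimension. We call a weak solution \emph{regular} if it is continuous on $\overline\Omega$. When $\partial\Omega$ is smooth, this is equivalent to $u\in W^{2,s}(\Omega)$ for all $s<\infty$.

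The question is whether every force admits a regular solution. On smooth domains the answer is yes for $n\le4$, by Gerhardt \cite{Ger} and Giaquinta and Modica \cite{GM}. It is also yes for small forces in all dimensions; see Farwig and Sohr \cite{FS}. For $n\ge5$ the energy is supercritical. Without a boundary, regular solutions were nevertheless constructed by Struwe \cite{S} for $n=5$, by Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR3,FR4} on the torus for $n\le15$, by Li and Yang \cite{LY} on $\bR^n$ for $n\le15$, and recently by Wang and Yang \cite{WY} in both settings for all $n$. These proofs rest on the maximum principle for the total head pressure $|u|^2/2+p$, on which the no-slip condition gives no boundary control. For \eqref{NS}, solutions that are regular in the interior are known for $n=5,6$ \cite{FR1,FR2}, and there is partial regularity at the boundary \cite{K,DG}.

We prove that large data regularity can fail at the boundary, even where the linear theory holds. Write $x=(x',z)\in\bR^{n-1}\times\bR$. In Section \ref{sec2} we construct a number $\ell\in(0,1)$ and a smooth function $H:(0,\infty)\to[0,\infty)$ with $H(\ell\rho)=\ell H(\rho)$, both independent of $n$. Put $H(0)=0$ and
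\begin{equation}\label{Dn}
D_n=\left\{(x',z):z>H\big(|x'|/\sqrt{n-1}\big)\right\}.
\end{equation}
This domain is invariant under $x\mapsto\ell x$. Its boundary is smooth away from the origin, and is a graph with Lipschitz constant $O(n^{-1/2})$.

\begin{theorem}\label{main}
There is an $n_0$ such that the following holds for $n\ge n_0$. Let $\Omega\subset\bR^n$ be any bounded domain that coincides with $D_n$ near the origin and is smooth elsewhere.
\begin{enumerate}
\item[(i)] There are $\alpha,C>0$ such that, for every bounded matrix field $F$, the $H_0^1$ solution of the Stokes system $-\Delta u+\nabla p=\dv F$, $\dv u=0$ satisfies
\begin{equation}\label{holder}
\|u\|_{C^\alpha(\overline\Omega)}\le C\|F\|_{L^\infty(\Omega)}.
\end{equation}
Problem \eqref{NS} has a solution in $C^\alpha(\overline\Omega)$ whenever $\|f\|_{L^\infty}$ is small.
\item[(ii)] There is an $f\in C_c^\infty(\bR^n)$, vanishing near the origin, for which \eqref{NS} has no regular solution, and no weak solution in $L^n(\Omega)$. For this force there is exactly one Leray solution. It is smooth on $\overline\Omega\setminus\{0\}$, and
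$$0<\limsup_{x\to0}|x||u(x)|<\infty.$$
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) shows that the singularity is produced by the nonlinear term. It does not follow from the general theory of Lipschitz domains, for which see \cite{FKV,Ki,DM}. Its proof gives a decay estimate for the Dirichlet integral, \eqref{decay} below. In dimensions $n\le4$ such an estimate makes every weak solution of \eqref{NS} continuous, since convection is then a small perturbation at small scales. We know of no earlier domain on which the Stokes problem is regular while \eqref{NS} has no regular solution.
\end{remark}

For smooth domains, Theorem \ref{main} rules out every a-priori bound that depends on the domain only through its size, its Lipschitz character and the constants in \eqref{holder}.

\begin{corollary}\label{smooth}
For $n\ge n_0$ there are $f\in C_c^\infty(\bR^n)$ and uniformly bounded, uniformly Lipschitz, $C^\infty$ domains $\Omega_i$, on which \eqref{holder} holds with $\alpha$ and $C$ independent of $i$, such that any weak solutions $u_i$ of \eqref{NS} in $\Omega_i$ satisfy $\|u_i\|_{L^n}\to\infty$.
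\end{corollary}

\begin{remark}
We do not settle the existence question on a fixed smooth domain, or in low dimensions such as $n=5$. The number $n_0$ comes from compactness arguments and is not computed. We do not claim that the forces in (ii) form an open set.
\end{remark}

A related question concerns scale-invariant solutions. On $\bR^n\setminus\{0\}$, $n\ge4$, there are no nonzero smooth $(-1)$-homogeneous solutions with $f=0$; see \v{S}ver\'ak \cite{Sv}. Bang, Gui, Liu, Wang and Xie \cite{BGLWX} excluded all nonzero solutions with $|u|\le C/|x|$. \v{S}ver\'ak asked in \cite{Sv} whether homogeneous solutions exist on the half-space with the no-slip condition, and noted that they would give boundary singularities of finite energy. Part (ii) of Theorem \ref{main} comes from a discretely self-similar solution on the slightly perturbed half-space $D_n$.

\begin{theorem}\label{dss}
For all large $n$ there is a nonzero solution $(u,p)$ of \eqref{NS} in $D_n$ with $f=0$, smooth on $\overline{D}_n\setminus\{0\}$, such that $\ell u(\ell x)=u(x)$.
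\end{theorem}

The proof uses $1/n$ as a small parameter. In the variable $t=-|x'|^2/(2n-2)$, the Laplacian tends to a heat operator, the boundary becomes a moving wall $z=h(t)$, and the vertical velocity $\vp$ of an axisymmetric flow formally satisfies
\begin{equation}\label{limit}
\Box^2\vp=-\partial_z(\vp\Box\vp),\qquad\Box=\partial_t-\partial_z^2,\qquad \vp=\vp_z=0\ \mbox{ on }z=h(t).
\end{equation}
Time runs towards the origin. A very short and very fast excursion of the wall, which we call a tooth, has two effects. It re-emits the wall value of $\vp_{zz}$ with any prescribed gain, and it creates a large quadratic term. We tune one tooth so that it cancels the growing linear mode. A sequence of further teeth amplifies the quadratic remainder until the original state is reproduced at a smaller scale.

Several ingredients are borrowed. Parabolic equations as high dimensional limits of elliptic ones appear in Perelman \cite{P} and Davey \cite{D}. Linear amplification combined with quadratic feedback is the mechanism proposed for subcritical transition in \cite{TTRD}. The rescaling of the return map in Section \ref{sec2} is the usual one near a homoclinic tangency \cite{PT}.

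Section \ref{sec2} treats \eqref{limit} and constructs the wall. Section \ref{sec3} contains a-priori estimates that are uniform in $n$. Theorem \ref{dss} is proved in Section \ref{sec4}, and Theorem \ref{main} and Corollary \ref{smooth} in Section \ref{sec5}.

\section{The limit equation}\label{sec2}

For a smooth wall $h(t)\ge0$ and $g\in L^2_tL^2_z$ we consider
\begin{equation}\label{lin}
\Box^2\vp=\partial_zg\quad\mbox{in }\{z>h(t)\},\qquad\vp=\vp_z=0\quad\mbox{on }z=h(t).
\end{equation}
Functions are extended by zero below the wall. A solution is always required to satisfy $\vp_t,\vp_{zz}\in L^\infty_tL^2_z$ and $\vp_{tz}\in L^2_tL^2_z$ on compact time intervals. Its \emph{state} is $\Phi(t)=(\vp,\vp_t)(t)$. A function on $\{t<0\}$ has \emph{degree} $\lambda\in\mathbb C$ if $\vp(\ell^2t,\ell z)=\ell^\lambda\vp(t,z)$. The aim of this section is the following result.

\begin{proposition}\label{wall}
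There are $\ell\in(0,1)$ and a smooth $h:(-\infty,0)\to[0,\infty)$, vanishing on some interval and satisfying $h(\ell^2t)=\ell h(t)$, with these properties.
\begin{enumerate}
\item[(a)] If $\re\lambda\le0$, then \eqref{lin} with $g=0$ has no nonzero solution of degree $\lambda$.
\item[(b)] Among functions of degree $-1$ that are square integrable in $z$, problem \eqref{limit} has a real solution $\vp_*\ne0$, and its linearization at $\vp_*$ has no nonzero solution.
\end{enumerate}
\end{proposition}

The function in \eqref{Dn} is $H(\rho)=h(-\rho^2/2)$.

\subsection{Linear preliminaries}

Let $E$ be the space of pairs $(\vp,\psi)$ on $(0,\infty)$ with $\vp(0)=\vp_z(0)=0$ and norm $(\|\vp_{zz}\|_2^2+\|\psi\|_2^2)^{1/2}$. Let $E_1=H_0^2\times L^2\subset E$.

For $h=0$, \eqref{lin} is the damped beam equation $\vp_{tt}-2\vp_{tzz}+\vp_{zzzz}=\partial_zg$, which is well posed in $E_1$ by the usual energy method. For smooth $h$, the substitution $y=z-h(t)$ only adds $2h'(\vp_t-\vp_{yy})+h''\vp-h'^2\vp_y$ to $g$, so the problem is again well posed in $E_1$. It is also well posed in $E$. For existence, subtract a cut-off of the solution on the whole line. For uniqueness, note that the difference of two solutions with the same data lies in $E_1$.

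\begin{lemma}\label{energy}
If $0\le h\le1$ and $h'\le c$ on $[-1,1]$, then
$$\sup_t\|\Phi(t)\|_E^2+\int_{-1}^1\|\vp_{tz}\|_2^2\le C(c)\Big(\|\Phi(-1)\|_E^2+\int_{-1}^1\|g\|_2^2\Big).$$
\end{lemma}

\begin{proof}
By approximation we may assume that $\vp$ is smooth. On the wall, $\vp_t=0$ and $\vp_{tz}=-h'\vp_{zz}$. Multiplication by $2\eta(z)\vp_t$ gives
\begin{equation}\label{en}
\begin{aligned}
\frac d{dt}\int\eta(\vp_t^2+\vp_{zz}^2)+4\int\eta\vp_{tz}^2&=h'\eta(h)\vp_{zz}(t,h)^2\\
&\quad-2\int\big(g(\eta\vp_t)_z+2\eta'\vp_{tz}(\vp_t+\vp_{zz})+\eta''\vp_t\vp_{zz}\big).
\end{aligned}
\end{equation}
Let $\chi(z)$ be a compactly supported cut-off equal to $1$ on $[0,1]$. Multiplication by $\chi\vp_z$ gives
$$\int_{-1}^t\vp_{zz}(\cdot,h)^2\le2\Big|\Big[\int\chi\vp_t\vp_z\Big]_{-1}^t\Big|+C\int_{-1}^t\|\Phi\|_E\big(\|\Phi\|_E+\|\vp_{tz}\|_2+\|g\|_2\big).$$
Also $\|\chi\vp_z(t)\|_2^2\le C\|\Phi(-1)\|_E^2+C\int_{-1}^t\|\Phi\|_E\|\vp_{tz}\|_2$. Insert these bounds in \eqref{en} with $\eta=1$, and apply the inequalities of Young and Gronwall.
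\end{proof}

Let $S(t)$ be the semigroup of the flat problem $h=0$, $g=0$. By \eqref{en} it is a contraction on $E$. With $K$ the heat kernel on $\bR$, put
$$G(t,z,w)=tK(t,z-w)-(t+zw)K(t,z+w),\qquad\Gamma(t,z)=\frac{z^2}{2t}K(t,z).$$
Then $\Box^2G=0$, and $G$ vanishes to second order at $z=0$ and at $w=0$. The flat solution with initial state $(\vp_0,\vp_1)$ is
\begin{equation}\label{green}
\int_0^\infty\big(G\vp_1+(G_t-2G_{ww})\vp_0\big)\,dw.
\end{equation}
From the formula for $G$ and Taylor's theorem,
\begin{equation}\label{greenb}
w^{-2}\|G\|_{L^2_z}+\|G_t\|_{L^2_z}+\|G_{ww}\|_{L^2_z}\le Ct^{-1/4},\qquad G=w^2\Gamma+O(w^3).
\end{equation}
The expansion holds in every Sobolev norm in $z$, together with its $t$-derivatives, for $t$ in compact subsets of $(0,\infty)$. Note that $\Gamma_{zz}(t,0)=(4\pi)^{-1/2}t^{-3/2}$.

Let $\Psi\in E_1$ be the state of $\Gamma$ at time $1$. For $\Phi\in E$, let $\sigma\Phi$ be the value of $\vp_{zz}$ at $z=0$ in the state $S(1)\Phi$. By \eqref{green}, $\sigma$ is a bounded functional on $E$.

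\subsection{A tooth}

For $0\le h\in C_c^\infty(-1,1)$, solve \eqref{limit} from $t=-1$ to $t=1$. Since $\|\vp\Box\vp\|_2\le C\|\Phi\|_{E_1}^2$, this defines an analytic map near $0$ in $E_1$,
$$\mathbf S_h(\Phi)=S_h\Phi+Q_h(\Phi)+O(\|\Phi\|^3).$$
Here $S_h\Phi$ is the final state of the solution $\vp$ of \eqref{lin} with $g=0$ and initial state $\Phi$. The term $Q_h(\Phi)$ is the final state of the solution $\vp^{(2)}$ with $g=-\vp\Box\vp$ and zero initial state.

\begin{lemma}\label{tooth}
Let $I\subset(0,\infty)$ be a compact interval and $\ve>0$. Let $\Phi_0\in E_1$ and $V\in E_1^*$ be real, with $\sigma\Phi_0\ne0$ and $V\Psi\ne0$. There are walls $0\le h_\kappa\in C_c^\infty(-1,1)$, depending smoothly on $\kappa\in I$, such that
$$\big\|S_{h_\kappa}-S(2)+\kappa\,\Psi\otimes\sigma\big\|_{E\to E_1}<\ve,\qquad|VQ_{h_\kappa}(\Phi_0)|>1/\ve.$$
\end{lemma}

\begin{proof}
Let $d>0$ be small, $c=2\kappa d^{-4}$ and $t_1=d/c$. We first use the sawtooth wall, equal to $ct$ on $[0,t_1)$ and to $0$ elsewhere. At $t_1$ the state is extended by zero from $(d,\infty)$ to $(0,\infty)$. All limits as $d\to0$ will be uniform in $\kappa\in I$.

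\smallskip
\emph{Step 1. The advancing wall.} Let $\|\Phi\|_E\le1$, and let $U$ be the flat solution with state $\Phi$ at $t=-1$. It has bounded derivatives of all orders near $(t,z)=(0,0)$, and $U_{zz}(0,0)=\sigma\Phi$. For $0<t<t_1$ write $\vp=U+W$ in $z>ct$, and put
$$Y=c(z-ct),\qquad\tau=c^2t,\qquad\widetilde\Box=c^{-2}\Box=\partial_\tau-\partial_Y-\partial_Y^2.$$
Then $\widetilde\Box^2W=0$ and $W$ has zero initial state. At $Y=0$ we have $W=-a(\tau)$ and $W_Y=-b(\tau)$, where $a=U(t,ct)$ and $b=c^{-1}U_z(t,ct)$. Since $U$ vanishes to second order at $z=0$,
$$a(0)=b(0)=0,\qquad|a|\le Cd^2,\qquad|a'|+|a''|+|b|+|b'|+|b''|\le Cd/c.$$
The function $W_0=-(a(1+Y)+bY)e^{-Y}$ has the same boundary data as $W$, and it is annihilated by $(\partial_Y+\partial_Y^2)^2$. Conjugation by $e^{Y/2+\tau/4}$ turns $\widetilde\Box$ into $\partial_\tau-\partial_Y^2$. Hence $v=e^{Y/2+\tau/4}(W-W_0)$ solves the flat problem, with initial state $O(d/c)$ and with a right hand side of norm at most $Ce^{\tau/4}d/c$ in $L^2_Y$. Since $S$ is a contraction, $\|v_{YY}\|_2+\|v_\tau\|_2\le Ce^{\tau/4}d/c$. Integration in $\tau$ gives the same bound for $\|v\|_2$. Thus
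\begin{equation}\label{layer}
\big\|e^{Y/2}\big(W+a(1+Y)e^{-Y}\big)\big\|_{H^2_Y}+\|e^{Y/2}W_\tau\|_{L^2_Y}\le Cd/c.
\end{equation}

\emph{Step 2. The linear term.} Just after $t_1$, the state $(\vp_0,\vp_1)$ of $\vp-U$ equals $-(U,U_t)$ for $z<d$ and $(W,W_t)$ for $z>d$. By \eqref{layer},
$$W_t=c^2(W_\tau-W_Y)=-c^2aYe^{-Y}+O(cd)$$
in the weighted $L^2$ norm. At $t_1$ we have $a=\frac12d^2\sigma\Phi+O(d^3)$. Therefore
\begin{equation}\label{moments}
\int z^2\vp_1=-\kappa\,\sigma\Phi+O(d),\qquad\int z^2|\vp_1|\le C,\qquad\int\big(z^3|\vp_1|+|\vp_0|\big)\le Cd.
\end{equation}
By \eqref{green} and \eqref{greenb}, $\vp-U\to-\kappa(\sigma\Phi)\Gamma$ in all Sobolev norms, locally uniformly for $t>0$ and uniformly in $\Phi$. This is the first assertion for the sawtooth.

\smallskip
\emph{Step 3. The quadratic term.} Now take $\Phi=\Phi_0$, so that $U$ and $\Box U$ are bounded for $t\ge0$. Let $U^{(2)}$ be the flat solution with $g=-U\Box U$ and zero state at $t=-1$. It is smooth for $t>-1$. For $0<t<t_1$, the difference $\vp^{(2)}-U^{(2)}$ solves the problem of Step 1 with $U^{(2)}$ in place of $U$, and with the additional right hand side $\partial_Y\tilde g$, where
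$$\tilde g=-c^{-1}\vp\,\widetilde\Box W-c^{-3}W\Box U,\qquad\|e^{Y/2}\tilde g\|_{L^2_Y}\le Cd^2/c.$$
By the flat energy estimate, this term does not affect \eqref{layer}. So by Step 2, the state of $\vp^{(2)}$ at $t_1$ makes a bounded contribution to $Q_h(\Phi_0)$. For any fixed $r>0$, so does the source on $[r,1]$.

Let $v(t,w)$ be the result of applying $V$ to the state of $G(\cdot,\cdot,w)$ at time $1-t$. For $0\le t\le\frac12$ it is smooth with bounded derivatives. It vanishes to second order at $w=0$, and $v_{ww}(0,0)=2V\Psi$. Duhamel's formula and integration by parts give
\begin{equation}\label{quad}
\begin{aligned}
VQ_h(\Phi_0)+O(1)&=\int_{t_1}^r\!\!\int v_z\vp\Box\vp\\
&=\int_{t_1}^r\!\!\int v_z\vp_z^2-\frac12\int_{t_1}^r\!\!\int(v_{zzz}+v_{zt})\vp^2+\frac12\Big[\int v_z\vp^2\Big]_{t_1}^r.
\end{aligned}
\end{equation}
The last two terms are bounded, because $\|\vp(t_1)\|_2\le C$, and $\|\vp(t)\|_2\le C(t-t_1)^{-1/4}$ by \eqref{greenb} and \eqref{moments}. The part $z>r$ of the first term is also bounded. Indeed, $(\vp_0,\vp_1)$ is exponentially small in $H^2\times L^2$ on $w>r/4$, while the kernel in \eqref{green} is smooth and rapidly decreasing for $w<r/2$, $z>r$.

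Fix $r$ so small that $v_z/(V\Psi)\ge z$ for $0\le t,z\le r$. By scaling, $\int_0^r\int_0^rz\Gamma_z^2=\infty$. Step 2 and Fatou's lemma show that $\int_{t_1}^r\int_0^rz\vp_z^2\to\infty$. Hence $|VQ_h(\Phi_0)|\to\infty$ as $d\to0$.

\smallskip
\emph{Step 4. Smoothing.} Fix $d$ so that both assertions hold for the sawtooth with $\ve/2$. Choose $0\le b_i\in C_c^\infty(0,1)$, first nondecreasing and then nonincreasing, with $b_i'\le1$ and $b_i(s)\to s$ on $[0,1)$. We claim that $h_\kappa(t)=d\,b_i(ct/d)$ will do for large $i$.

Let $\kappa_i\to\kappa$ and $\Phi_i\rightharpoonup\Phi$ in $E$. Let $\vp_i$ and $U_i$ be the corresponding solutions for the smoothed wall and the flat wall. Lemma \ref{energy} bounds $\vp_i$ uniformly, since it uses only an upper bound on $h'$. By uniqueness, $\vp_i$ converges weakly to the sawtooth solution for $t<t_1$. By the equation, the states at the end of the tooth converge weakly on $z>d$. On $z<d$ they converge weakly to zero: apply \eqref{en} during the retreat, whose duration tends to zero, with $\eta\ge0$ supported in $z<d$. So these states converge weakly to the extension by zero.

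The states of $\vp_i-U_i$ are bounded in $E_1$. They are uniformly small near $z=\infty$, by \eqref{en} with a slowly varying $\eta$ that vanishes on $[0,1]$. The smoothing in \eqref{green} therefore makes them converge strongly in $E_1$ at $t=1$. The same is true for the sawtooth walls with parameters $\kappa_i$. This proves convergence of the linear maps in norm, uniformly in $\kappa$.

Finally, for $\Phi_i=\Phi_0$, the $\vp_i$ are bounded and converge locally uniformly, so $\vp_i\Box\vp_i$ is bounded in $L^\infty_tL^2_z$ and converges weakly to $\vp\Box\vp$. The same argument then gives weak convergence of the quadratic terms.
\end{proof}

\subsection{Proof of Proposition \ref{wall}}

For small $\theta>0$ let $Z(\vp,\psi)(z)=(\theta\vp(\theta z),\theta^3\psi(\theta z))$. This is the scaling symmetry of \eqref{limit}. The operator $B=ZS(2)$ has norm at most $\theta^{5/2}$ on $E$, and at most $C\theta^{1/2}$ on $E_1$. By Lemma \ref{tooth}, $B-\kappa Z\Psi\otimes\sigma$ is a limit, on both spaces, of operators $ZS_h$.

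\smallskip
\emph{Step 1. The amplifying tooth.} For $i\ge1$ put
$$\beta_i=\sigma B^{i-1}Z\Psi=\theta^{3i}\,\Gamma_{zz}\big(1+2\theta^2+\dots+2\theta^{2i-2}+\theta^{2i},0\big).$$
Then $0<\beta_i\le\theta^{3i-3}\beta_1$. Let $\kappa_0=2/\beta_1$. In $|\mu|>\|B\|$, the spectrum of $B-\kappa_0Z\Psi\otimes\sigma$ consists of the zeros, counted with multiplicity, of
$$\mu\big(1+\kappa_0\sigma(\mu-B)^{-1}Z\Psi\big)=\mu+2+\kappa_0\sum_{i\ge2}\beta_i\mu^{1-i}=\mu+2+O(\theta^{1/2}).$$
For small $\theta$ there is exactly one zero. It is simple, real and close to $-2$. The right and left eigenvectors $e=(\mu-B)^{-1}Z\Psi$ and $e^*=\sigma(\mu-B)^{-1}$ satisfy
$$\sigma e=e^*Z\Psi=-1/\kappa_0,\qquad e^*Be=\sum_{i\ge2}(i-1)\beta_i\mu^{-i}>0.$$

Fix such a $\theta<1/81$, with $\|B\|_{E_1\to E_1}<1/4$. By Lemma \ref{tooth} and the stability of the spectrum, there is a wall $h_A$ for which
$$\mathbf A:=Z\mathbf S_{h_A}=A+A_2+\cdots$$
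has the following properties. The linear part $A$ has a simple eigenvalue $\mu\in(-3,-1)$. Its eigenvectors are again denoted by $e\in E_1$ and $e^*\in E^*$, now normalized by $e^*e=1$. With $\Pi=e\otimes e^*$ and $R=A-\mu\Pi$,
\begin{equation}\label{R}
\|R^i\|_{E\to E}\le C(2\theta^{5/2})^i,\qquad\|R^i\|_{E_1\to E_1}\le C3^{-i}.
\end{equation}
Moreover, $e^*Be$ and $(e^*Z\Psi)(\sigma e)$ are nonzero and have the same sign.

\smallskip
\emph{Step 2. The cancelling tooth.} For a second map $\mathbf T=Z\mathbf S_{h_T}=T+T_2+\cdots$, define
$$e_2=\sum_{i\ge1}\mu^{-2i}R^{i-1}(1-\Pi)A_2(e),\qquad q_0=e^*T_2(e)+\sum_{i\ge0}\mu^{-i-1}e^*A_2(R^iTe).$$
We choose $h_T$ so that
\begin{equation}\label{tuned}
e^*Te=0,\qquad q:=q_0+e^*Te_2\ne0.
\end{equation}
To do so, take a compact interval $I\subset(0,\infty)$ on which $e^*Be-\kappa(e^*Z\Psi)(\sigma e)$ changes sign. Apply Lemma \ref{tooth} with $\Phi_0=e$, $V=e^*Z$ and $\ve$ small. The intermediate value theorem gives a $\kappa\in I$ with $e^*Te=0$. For this $\kappa$ we have $|e^*T_2(e)|>1/\ve$, whereas the other terms of $q$ are bounded independently of $\ve$. This proves \eqref{tuned}.

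Let $J$ be a large even integer, $\ell=\theta^{J+1}$, and $s_i=-2\theta^{2i}/(1-\theta^2)$ for $i\in\mathbb Z$. On $[s_i,s_{i+1}]$ define
$$h(t)=\theta^ih_i\big(\theta^{-2i}(t-s_i)-1\big),$$
where $h_i=h_T$ if $J+1$ divides $i$, and $h_i=h_A$ otherwise. The rescaled period map of \eqref{limit} is then $\mathbf A^J\circ\mathbf T$.

\smallskip
\emph{Step 3. Proof of (a).} A nonzero solution of degree $\lambda$ gives an eigenvector in $E$ of $A^JT=(\mu^J\Pi+R^J)T$, with eigenvalue $\ell^{1+\lambda}$. Since $\Pi T\Pi=0$, \eqref{R} gives
$$\|(A^JT)^2\|_{E\to E}\le C(6\theta^{5/2})^J<\ell^2$$
for large $J$. Hence $\re\lambda>0$.

\smallskip
\emph{Step 4. Proof of (b).} We need a nonzero fixed point of $\mathbf A^J\circ\mathbf T$ in $E_1$ at which the derivative does not have the eigenvalue $1$. Put $\ve=\mu^{-J}$, and write states as $\ve ae+\ve^2X$, with $(a,X)$ in a bounded subset of the complexification of $\bR\times\ker e^*$. Let
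$$\Phi_0=\mathbf T(\ve ae+\ve^2X)=\ve aTe+\ve^2\big(TX+a^2T_2(e)\big)+O(\ve^3)$$
and $\Phi_{i+1}=\mathbf A(\Phi_i)$. Then
\begin{equation}\label{duh}
\Phi_i=A^i\Phi_0+\sum_{l<i}A^{i-1-l}\big(A_2(\Phi_l)+O(\|\Phi_l\|^3)\big).
\end{equation}
Since $\Pi Te=0$, induction gives
$$\|\Phi_i-\ve aR^iTe\|\le C_1\ve^2|\mu|^i,\qquad0\le i\le J.$$
Indeed, if this holds for $l<i$, the sum in \eqref{duh} is at most $C\ve^2|\mu|^i(1+C_1^2\ve)$.

Apply $e^*$ to \eqref{duh}. For each fixed $l\ge0$, as $J\to\infty$,
$$\ve^{-1}e^*\Phi_{J-l}\to\mu^{-l}a',\qquad a':=e^*TX+q_0a^2.$$
Next apply $1-\Pi$, and use \eqref{R} and $3^{-J}=o(\ve)$. This first gives $(1-\Pi)\Phi_{J-l}=O(\ve^2)$, and then $\ve^{-2}(1-\Pi)\Phi_J\to a'^2e_2$. So in the coordinates $(a,X)$ the period map converges to
$$(a,X)\mapsto(a',a'^2e_2).$$
The convergence is uniform on bounded sets, and hence holds in $C^1$ by analyticity. The limit map has the fixed point $(q^{-1},q^{-2}e_2)$. Its derivative there has rank one, with nonzero eigenvalue $2$. The implicit function theorem gives the required real fixed point for all large $J$. \qed

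\section{A-priori estimates uniform in the dimension}\label{sec3}

From now on $h$, $H$ and $\ell$ are fixed, and $n$ is large. In Sections \ref{sec3} and \ref{sec4}, constants are independent of $n$ unless we say otherwise. Put
$$m=n-1,\qquad\delta=m^{-1/2},\qquad\rho=\delta|x'|,\qquad t=-\rho^2/2.$$
We work in $D=\{z>H(\rho)\}\subset\bR^k\times\bR$, where $k=m$ or $k=m+2$.

A function $F$ has \emph{degree} $\mu$ if $F(\ell x)=\ell^\mu F(x)$. It has \emph{order} $j$ if, as a function of $\omega=x'/|x'|$, it is a spherical harmonic of degree $j$. On such functions the Laplacian in $x'$ is
\begin{equation}\label{L}
L=\delta^2\Big(\partial_\rho^2+\frac{k-1}\rho\partial_\rho-\frac{j(j+k-2)}{\rho^2}\Big).
\end{equation}
If $F$ and $F'$ have degrees $\mu$ and $\mu'$ with the same imaginary part, we set
$$\langle F,F'\rangle=\int_1^{1/\ell}\!\!\int_{H(\rho)}^\infty\int_{S^{k-1}}F\,\overline{F'}\,\rho^{-\re(\mu+\mu')-2}\,d\omega\,dz\,d\rho,\qquad\|F\|^2=\langle F,F\rangle,$$
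where $d\omega$ has total mass one. The density is invariant under $x\mapsto\ell x$. So any fundamental domain may be used, and integration by parts leaves no terms at $\rho=1$ and $\rho=1/\ell$. Multiplication by a power of $\rho$ preserves the norm. If $F$ is smooth on $\overline D\setminus\{0\}$, its norm is finite when
$$\nu(F):=-\re\mu-\tfrac12>0.$$
We let $\|F\|_*$ be the supremum of $|\langle F,\xi\rangle|$ over all $\xi$ of degree $\mu+2$ that vanish on $\partial D$ and satisfy $\|\nabla\xi\|^2+\|\xi\|^2\le1$.

A function $\vp$ is \emph{admissible} if it is smooth on $\overline D\setminus\{0\}$, vanishes together with its gradient on $\partial D\setminus\{0\}$, and has a degree $\lambda$ with $-n/2\le\re\lambda\le0$.

We first use these notions on the half-space, whose vertical variable we call $y$. There we put $\Delta_0=L+\partial_y^2$ and
$$N(\vp)=\|\nabla L\vp\|+\|\nabla\vp_{yy}\|+\|L\vp\|+\|\vp_{yy}\|.$$

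\begin{lemma}\label{flat}
On the half-space, let $F$ have order $j$, with $\frac12\le\nu=\nu(F)\le\frac n2+2$. Then
\begin{align}
\|\nabla_{x'}F\|^2+(\nu+j)\|F\|^2&\le-C\re\langle LF,F\rangle,\label{M1}\\
\|F\|+\|F_\rho\|+\delta^2\|F_{\rho\rho}\|&\le C\|LF\|.\label{M2}
\end{align}
If $\vp$ is admissible of order $j$, and $\Lambda=1+j+|\re\lambda|$, then
\begin{equation}\label{flatest}
N(\vp)+\Lambda^{1/2}\big(\|L\vp\|+\|\vp_{yy}\|\big)\le C\|\Delta_0^2\vp\|_*.
\end{equation}
\end{lemma}

\begin{proof}
Use the fundamental domain $1<y<1/\ell$, and take the Mellin transform in $\rho$. This expands $F$ in powers $\rho^s$, $s=-\nu+i\tau$, on which $-\rho^2L$ acts as multiplication by
$$a(s)=\delta^2(j-s)(j+k-2+s),\qquad\re a(s)=\delta^2\big((j+\nu)(j+k-2-\nu)+\tau^2\big).$$
Here $j+k-2-\nu\ge(j+m)/3$. The symbol of $\|\nabla_{x'}F\|^2$ is $\delta^2(|s|^2+j(j+k-2))$. So \eqref{M1} and \eqref{M2} follow from Plancherel's theorem. Since $|a(s-2)|\le C|a(s)|$, we also have
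\begin{equation}\label{M3}
|\langle LF',F\rangle|\le C\|F'\|\|LF\|
\end{equation}
when the degree of $F'$ is two less than that of $F$.

Both $L\vp$ and $L\vp_y$ vanish at $y=0$. Therefore
$$-\re\langle\Delta_0^2\vp,L\vp\rangle=-\re\langle L(L\vp),L\vp\rangle+2\|L\vp_y\|^2-\re\langle L\vp_{yy},\vp_{yy}\rangle.$$
By \eqref{M1}, the squares of all quantities on the left of \eqref{flatest}, except $\|\vp_{yyy}\|$, are at most $C\|\Delta_0^2\vp\|_*N(\vp)$.

For the remaining one, let $F=\vp_y(x',y)-4\vp_y(x',y/4)$ and test with $\xi=F_y$, which vanishes at $y=0$. Then
$$-\re\langle\vp_{yyyy},\xi\rangle=\re\langle\vp_{yyy},\xi_y\rangle\ge\tfrac12\|\vp_{yyy}\|^2,\qquad|\langle L\vp_{yy},\xi\rangle|\le C\|L\vp_y\|\|\vp_{yyy}\|.$$
By \eqref{M3}, $|\langle L^2\vp,\xi\rangle|=|\langle L(L\vp_y),F\rangle|\le C\|L\vp_y\|^2$. Hence also $\|\vp_{yyy}\|^2\le C\|\Delta_0^2\vp\|_*N(\vp)$, and \eqref{flatest} follows.
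\end{proof}

We flatten $D$ by
$$y=z-\chi(z/\rho)H(\rho).$$
Here $\chi=1$ on a neighborhood of $[0,\sup H/\rho]$, $\chi=0$ on $[R_0,\infty)$, and $\chi$ varies so slowly that $|y_z-1|\le\eta$. The small number $\eta$ is fixed in the next lemma, independently of $n$. The norms $\|\cdot\|$ and $\|\cdot\|_*$ in the two coordinate systems are uniformly equivalent. The operators $L$, $\Delta_0$ and the norm $N$ always refer to $(x',y)$. We write $\|\cdot\|_{loc}$ for the norm restricted to $z\le R_0\rho$, and
$$[\vp]=\|L\vp\|_{loc}+\|\vp_{yy}\|_{loc}.$$

\begin{lemma}\label{curved}
If $\vp$ is admissible on $D$ and has order $j$, then
$$N(\vp)+\Lambda^{1/2}[\vp]\le C\|\Delta^2\vp\|_*+C[\vp].$$
\end{lemma}

\begin{proof}
By the chain rule, $\Delta=\Delta_0+P$, where
$$P=\delta^2b_1\partial_\rho\partial_y+b_2\partial_y^2+b_3\partial_y,\qquad b_1=2y_\rho,\quad b_2=|\nabla y|^2-1,\quad b_3=\Delta y.$$
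The $b_i$ are functions of $(\rho,y)$ supported in $y\le R_0\rho$. On $1\le\rho\le1/\ell$ their derivatives are bounded uniformly in $n$, and $|b_2|\le3\eta$. Integration by parts gives
\begin{equation}\label{P}
\|PF\|_*\le(3\eta+C\delta)\|F_y\|+C\|F\|_{loc}.
\end{equation}
For the term with $b_1$, note that $\delta|\xi_\rho|\le|\nabla\xi|$. The $\rho$-derivative of the weight contributes a factor $O(n)$, which is compensated by $\delta^2$, and the resulting term is integrated by parts once more in $y$.

We have $\Delta^2-\Delta_0^2=2P\Delta_0+P^2+[\Delta_0,P]$. We apply \eqref{P} to $F=\Delta_0\vp$ and to $F=P\vp$. For the commutator we use
$$[\Delta_0,b]=2\delta^2b_\rho\partial_\rho+2b_y\partial_y+\Delta_0b,\qquad[L,\rho\partial_\rho]=2L.$$
These show that $[\Delta_0,P]\vp$ is a combination, with coefficients like the $b_i$, of
$$\delta^4\vp_{\rho\rho y},\quad\delta^2\vp_{\rho yy},\quad\delta^2\vp_{\rho y},\quad\delta^2L\vp_y,\quad\vp_{yyy},\quad\vp_{yy},\quad\vp_y.$$
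The first four have norm at most $C\delta N(\vp)$, by the definition of $N$ and by \eqref{M2} for $\vp_y$. The last three contribute at most $C[\vp]$ to the dual norm, by integration by parts and Poincar\'e's inequality in $y$. Thus
\begin{equation}\label{pert}
\|(\Delta^2-\Delta_0^2)\vp\|_*\le(7\eta+C\delta)N(\vp)+C[\vp].
\end{equation}
The constant in \eqref{flatest} does not depend on $\eta$. Fix $\eta$ small, and then take $n$ large.
\end{proof}

In the next lemma, a function $Y(\omega)\vp(\rho,z)$, with $Y$ a normalized spherical harmonic, is identified with its profile $\vp$. Local convergence includes the wall.

\begin{lemma}\label{compact}
Let $n\to\infty$. Let $\vp_n$ be admissible functions of this form, of a fixed order $j$ and of degrees $\lambda_n\to\lambda$. Suppose that $N(\vp_n)$ is bounded, and that $\|\Delta^2\vp_n-\partial_zg_n\|_*\to0$, where $g_n\rightharpoonup g$ in $L^2$ on $1<\rho<1/\ell$. Then along a subsequence $\vp_n\to\vp$ locally uniformly, and $\partial_y^2\vp_n$, $L\vp_n$ and $\Delta\vp_n$ converge strongly in $L^2_{loc}$. The function $\rho^{-j}\vp$ has degree $\lambda-j$, and solves \eqref{lin} with $\rho^{-j}g$ in place of $g$.
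\end{lemma}

\begin{proof}
By \eqref{M2}, $\partial_y\vp_n$ is bounded in $L^2_\rho H^2_y\cap H^1_\rho L^2_y$. This gives the compactness of $\vp_n$ and of $\partial_y^2\vp_n$.

The functions $\zeta_n=\Delta_0\vp_n$ are bounded in $L^2_\rho H^1_y$, and $\delta\partial_\rho\zeta_n$ is bounded in $L^2$. By \eqref{pert}, $\Delta_0\zeta_n=G_0+\partial_yG_1+\delta\partial_\rho G_2$ with the $G_i$ bounded in $L^2$. Hence, by \eqref{L}, $\partial_\rho(\zeta_n+r_n)$ is bounded in $L^2_\rho H^{-1}_y$ for some $r_n$ of size $O(\delta)$ in $L^2$. As in the Aubin--Lions lemma, $\zeta_n$ is precompact in $L^2_{loc}$. So are $L\vp_n$ and $\Delta\vp_n$.

By \eqref{L}, $\rho^{-j}\Delta\rho^j$ tends to $\partial_z^2+\rho^{-1}\partial_\rho=-\Box$. This gives the equation for $\psi=\rho^{-j}\vp$. In the flattened variables, $\psi_y\in L^2H^2\cap H^1L^2$ and $\psi_t\in L^2H^1_0$, and the equation gives $\psi_{tt}\in L^2H^{-1}$. Thus $\psi_{yy}$ and $\psi_t$ are continuous with values in $L^2$, and $\psi$ is a solution in the sense of Section \ref{sec2}.
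\end{proof}

\begin{proposition}\label{apriori}
For large $n$, every admissible $\vp$ satisfies $N(\vp)\le C\|\Delta^2\vp\|_*$.
\end{proposition}

\begin{proof}
By orthogonality it suffices to treat a single spherical harmonic, with $C$ independent of $j$. If the estimate fails, there is a sequence with $n\to\infty$, $N(\vp_n)=1$ and $\|\Delta^2\vp_n\|_*\to0$. By Lemma \ref{curved}, $[\vp_n]$ is bounded below and $\Lambda$ is bounded. The imaginary part of a degree matters only modulo $2\pi/\log\ell$. So we may assume that $j$ is fixed and $\lambda_n\to\lambda$. Lemma \ref{compact} now gives a nonzero solution of \eqref{lin} with $g=0$, of degree $\lambda-j$. This contradicts Proposition \ref{wall}(a).
\end{proof}

We deduce a Liouville theorem for the Stokes system. No symmetry is assumed.

\begin{proposition}\label{liouville}
Let $n$ be large. Suppose that $\Delta u=\nabla p$ and $\dv u=0$ in $D_n$, where $u$ is complex valued, smooth on $\overline D_n\setminus\{0\}$, and zero on $\partial D_n\setminus\{0\}$. If $u$ has degree $\lambda$ with $-n/2\le\re\lambda\le0$, then $u=0$.
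\end{proposition}

\begin{proof}
Let $F$ vanish on $\partial D_n$, with $\frac12\le\nu(F)\le\frac n2+2$. The proof of \eqref{M1}, applied to the extension of $F$ by zero, gives
\begin{equation}\label{coer}
\|\nabla F\|^2+\|F\|^2\le C|\langle\Delta F,F\rangle|.
\end{equation}
Take $F=yp_z$. Since $p$ is harmonic, $\Delta F=2\nabla y\cdot\nabla p_z+p_z\Delta y$. Also $y\nabla p_z=\nabla F-p_z\nabla y$. So the right hand side of \eqref{coer} is at most $C\|p_z\|(\|\nabla F\|+\|F\|+\|p_z\|)$. Together with Hardy's inequality in $z$, this gives
\begin{equation}\label{press}
\|\nabla p\|\le C\|y\nabla p_z\|\le C\|p_z\|.
\end{equation}

Next we show that
\begin{equation}\label{vel}
\|u\|_{loc}+\|\nabla u\|_{loc}\le C\|\nabla p\|.
\end{equation}
For $\re\lambda\le-1$ this is \eqref{coer} with $F=u$. For $-1<\re\lambda\le0$, multiply the equation by $\bar u\,|x|^{2-n-2\re\lambda}$. The weight is superharmonic, and therefore
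$$\|\gamma^{1/2}\nabla u\|^2\le\|\nabla p\|\|\gamma u\|,\qquad\gamma=\big(1+\delta^2z^2/\rho^2\big)^{1-n/2-\re\lambda}.$$
The function $\gamma$ decreases in $z$, is bounded below on $z\le R_0\rho$, and satisfies $\int_0^\infty z\gamma\,dz\le C\rho^2$. Since $|u(x',z)|^2\le z\gamma^{-1}\int\gamma|\partial_zu|^2dz$, we get $\|\gamma u\|\le C\|\gamma^{1/2}\nabla u\|$. This proves \eqref{vel}. In both cases we also see that $\nabla p=0$ implies $u=0$.

Let $a=\chi(z/\rho)\nabla H=\delta\chi H'(\rho)\,\omega$, and let $\vp=u_n-a\cdot u$. On the boundary, $\vp=0$ and $\vp_z=\dv u=0$, so $\vp$ is admissible. We have
\begin{align*}
\Delta\vp&=p_z-a\cdot\nabla p-2\nabla a:\nabla u-\Delta a\cdot u,\\
\Delta^2\vp&=-\dv G+2\Delta a\cdot\nabla p-\Delta^2a\cdot u,\qquad G_i=4\partial_ia_l\,\partial_lp+4\partial_i\partial_ja_l\,\partial_ju_l.
\end{align*}
The fields $a$, $\Delta a$ and $\Delta^2a$ have the form $\delta b(\rho,z)\omega$, where $b$ is supported in $z\le R_0\rho$ and has uniformly bounded derivatives on $1\le\rho\le1/\ell$. Since $|x'|=\rho/\delta$, the Euclidean norms of $\nabla a$ and $\nabla^2a$ are $O(\delta)$ there. Those of $(\omega\cdot\nabla)a$ and $(\omega\cdot\nabla)\nabla a$ are $O(\delta^2)$. Integration by parts gives $\|\dv G\|_*\le C\|G\|+C\delta^{-1}\|G\cdot\omega\|$. By \eqref{press} and \eqref{vel}, it follows that
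$$\|\Delta\vp-p_z\|+\|\Delta^2\vp\|_*\le C\delta\|p_z\|.$$
Since $\|\Delta\vp\|\le CN(\vp)$, Proposition \ref{apriori} gives $\|p_z\|\le C\delta\|p_z\|$. For large $n$ we conclude that $\nabla p=0$ and $u=0$.
\end{proof}

\section{Proof of Theorem \ref{dss}}\label{sec4}

To a function $\vp(\rho,z)$ we associate the divergence-free field
\begin{equation}\label{field}
\mathcal U[\vp]=\big(-\delta\rho\,\vp_z\,\omega,\ \vp+\delta^2\rho\,\vp_\rho\big)
\end{equation}
on $D_n$. We regard $\vp$ itself as a function of order $0$ with $k=m+2$. With $r=|x'|$, the scalar vorticity $\partial_ru_n-\partial_z(u\cdot\omega)$ of $u=\mathcal U[\vp]$ then equals $r\Delta\vp/m$. The stationary vorticity equation becomes
\begin{equation}\label{stream}
\Delta^2\vp=\partial_z(\vp\Delta\vp)+\mathcal R(\vp,\vp),
\end{equation}
where
$$\mathcal R(\vp,\psi)=\delta^2\partial_z(\rho\vp_\rho\Delta\psi)-\delta^2\rho^{-1}\partial_\rho(\rho^2\vp_z\Delta\psi).$$

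\emph{Step 1. Function spaces.} Let $X_n$ be the completion of the real admissible functions of order $0$ and degree $-1$ in the norm $\|\Delta^2\vp\|_*$. Let $Y_n$ be the completion of the real smooth functions of order $0$ and degree $-5$ in $\|\cdot\|_*$. The quotient of $\overline D\setminus\{0\}$ by the dilation is a compact smooth manifold with boundary. On it the Dirichlet problem for $\Delta^2$ is strongly elliptic, and so has index zero. It is injective by Proposition \ref{apriori}. Hence $\Delta^2:X_n\to Y_n$ is an isometric isomorphism.

Apply Proposition \ref{apriori}, then \eqref{M2} to $\vp$ and $\vp_y$, and then the one dimensional Sobolev inequalities. This gives
\begin{equation}\label{sup}
\|\Delta\vp\|+\sup_{1\le\rho\le1/\ell}\big(|\vp|+|\vp_z|+\delta|\vp_\rho|\big)\le CN(\vp)\le C\|\vp\|_{X_n}.
\end{equation}
For fixed $n$, the functions under the supremum tend to zero as $z\to\infty$, by density. By \eqref{sup}, the bilinear maps $\partial_z(\vp\Delta\psi)$ and $\mathcal R(\vp,\psi)$ from $X_n\times X_n$ to $Y_n$ have norms at most $C$ and $C\delta$, respectively. Lemma \ref{compact} extends to $X_n$ by density.

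\smallskip
\emph{Step 2. An approximate solution.} Let $g_*=-\vp_*\Box\vp_*$, and define $\vp_n\in X_n$ by $\Delta^2\vp_n=\partial_zg_*$. By Lemma \ref{compact} and Proposition \ref{wall}(a), $\vp_n\to\vp_*$ locally uniformly and $\Delta\vp_n\to-\Box\vp_*$ in $L^2_{loc}$.

To control large $z$, let $\eta_R=\eta_0(\log(z/\rho)/\log R)$, where $\eta_0$ is smooth, $\eta_0=0$ on $(-\infty,1]$, and $\eta_0=1$ on $[2,\infty)$. On $1\le\rho\le1/\ell$, all derivatives of $\eta_R$ in $(\rho,z)$ are $O(1/\log R)$. By \eqref{M2}, $\|[\Delta^2,\eta_R]\vp_n\|\le CN(\vp_n)/\log R$. Thus
$$\|\eta_R\vp_n\|_{X_n}\le C\|\eta_Rg_*\|+C/\log R,$$
which tends to zero as $R\to\infty$, uniformly in $n$. By \eqref{sup}, on the whole strip $1\le\rho\le1/\ell$,
\begin{equation}\label{conv}
\vp_n\to\vp_*\ \mbox{ uniformly},\qquad\Delta\vp_n\to-\Box\vp_*\ \mbox{ in }L^2.
\end{equation}
So $\vp_n$ solves \eqref{stream} up to an error that tends to zero in $Y_n$.

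\smallskip
\emph{Step 3. An exact solution.} We claim that the operators
$$\mathcal L_n\psi=\Delta^2\psi-\partial_z(\vp_n\Delta\psi+\psi\Delta\vp_n)$$
from $X_n$ to $Y_n$ have uniformly bounded inverses for large $n$. Each is a compact perturbation of $\Delta^2$, by local compactness and the decay of $\vp_n$ and $\Delta\vp_n$ in $z$. So it suffices to prove a uniform lower bound.

Suppose that $\|\psi_n\|_{X_n}=1$ and $\mathcal L_n\psi_n\to0$ along a sequence $n\to\infty$. By Lemma \ref{compact} and \eqref{conv}, a subsequence converges locally to a solution of the linearization of \eqref{limit} at $\vp_*$. This limit has degree $-1$, and it is square integrable in $z$ by \eqref{M2}. By Proposition \ref{wall}(b) it is zero. The local strong convergence, together with \eqref{sup} and \eqref{conv}, now gives $\vp_n\Delta\psi_n+\psi_n\Delta\vp_n\to0$ in $L^2$. Hence $\|\psi_n\|_{X_n}\to0$, a contradiction.

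The contraction mapping principle now gives, for large $n$, a solution $\vp\in X_n$ of \eqref{stream} with $\|\vp-\vp_n\|_{X_n}\to0$. It is nonzero by \eqref{conv}. So $u=\mathcal U[\vp]$ is nonzero, has degree $-1$, and vanishes on the boundary. By \eqref{sup} and scaling,
\begin{equation}\label{bound}
\rho|\vp|+\rho^2|\vp_z|+\delta\rho^2|\vp_\rho|\le C,\qquad|u|\le\frac C\rho=\frac{C\sqrt m}{|x'|}.
\end{equation}

\emph{Step 4. Smoothness.} In this step constants may depend on $n$. Off the axis $x'=0$, the field $u$ is a locally bounded $H^1$ solution of the vorticity equation. It therefore solves the Navier-Stokes equations, and it is smooth up to the boundary. The pressure can be normalized to have degree $-2$.

Line singularities with $|u|\le C/|x'|$ are removable by \cite{GLWX}. In our case there is a short direct argument. By the decay noted after \eqref{sup}, we have $|u|\le\ve/|x'|$ near any point of the positive axis, with $\ve$ as small as we like. Interior estimates give $|\nabla u|+|p|\le C|x'|^{-2}$, so $u$ is an $H^1$ weak solution across the axis. For balls centered on the axis, let $\mathcal E(r)$ be the mean of $|u|^2+r^2|\nabla u|^2$ over $B_r$. Compare $u$ with the Stokes solution that has the same values on $\partial B_r$, and estimate $\||u|^2\|_{L^2(B_r)}$ by Hardy's inequality in $x'$. This gives
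$$\mathcal E(\vartheta r)\le C(1+\ve^2\vartheta^{-n})\mathcal E(r),\qquad0<\vartheta<\tfrac12.$$
Taking first $\vartheta$ and then $\ve$ small, we get $\mathcal E(r)\le C/r$. Interior estimates then give $|u|\le C|x'|^{-1/2}$. Thus $u\in L^s_{loc}$ for some $s>n$, and $u$ is smooth. So is $\vp$, which equals $m\int_0^1u_n(sx',z)s^{m-1}ds$ near the axis. Theorem \ref{dss} is proved. \qed

\section{Proof of Theorem \ref{main}}\label{sec5}

We use the standard local theory of the Stokes system, for which see \cite{Ga,GM}.

\begin{proof}[Proof of (i)]
Let $\mathcal H$ be the Hilbert space of complex $H^1$ solutions of the homogeneous Stokes system in $D_n\cap B_1$ that vanish on $\partial D_n\cap B_1$. The operator $v\mapsto v(\ell\,\cdot)$ is compact on $\mathcal H$, by Caccioppoli's inequality and Rellich's theorem. An eigenvector with eigenvalue $\ell^\lambda$ extends to a solution of degree $\lambda$ on $D_n$. Its Dirichlet integral near the origin is finite, so $\re\lambda>1-n/2$. By Proposition \ref{liouville}, $\re\lambda>0$. The spectral radius is therefore less than one.

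By scaling, there is a $\beta\in(0,1)$ such that
\begin{equation}\label{decay}
\int_{D_n\cap B_r}|\nabla v|^2\le C\Big(\frac rR\Big)^{n-2+2\beta}\int_{D_n\cap B_R}|\nabla v|^2,\qquad0<r<R,
\end{equation}
for all homogeneous solutions $v$ in $D_n\cap B_R$ that vanish on $\partial D_n\cap B_R$.

Let $u$ solve the Stokes system with right hand side $\dv F$. Let $v$ be the homogeneous solution in $D_n\cap B_R$ with the same boundary values. Then $\int|\nabla(u-v)|^2\le CR^n\|F\|_\infty^2$. For $\alpha<\beta$, Campanato's iteration gives
\begin{equation}\label{morrey}
\int_{\Omega\cap B_r(x)}|\nabla u|^2\le Cr^{n-2+2\alpha}\|F\|_\infty^2
\end{equation}
at $x=0$, and hence whenever $r\ge c|x|$. At scales below $c|x|$ the rescaled boundary is uniformly smooth. There the classical interior and boundary decay estimates take the place of \eqref{decay}, and \eqref{morrey} follows for all $x$ and $r$. Morrey's lemma gives \eqref{holder}.

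A bounded force can be written as $f=\dv F_0$ with $\|F_0\|_\infty\le C\|f\|_\infty$. If $f$ is small, then by \eqref{holder} the map that sends $v$ to the Stokes solution with $F=F_0-v\otimes v$ is a contraction of a small ball in $L^\infty$. Its fixed point solves \eqref{NS}.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $\vp$ and $p$ be as in Section \ref{sec4}. Let $\chi_r=\chi_0((\rho^2+z^2)/r^2)$, where $\chi_0$ is a fixed compactly supported cut-off equal to $1$ near $0$. Choose $r_0$ so small that $\Omega$ and $D_n$ agree near the support of $\chi_{r_0}$, and put
$$u=\mathcal U[\chi_{r_0}\vp],\qquad f=-\Delta u+(u\cdot\nabla)u+\nabla(\chi_{r_0}p).$$
The force $f$ vanishes near the origin and is smooth up to the boundary, so it extends to an element of $C_c^\infty(\bR^n)$. Near the origin, $u$ is the solution of Theorem \ref{dss}. Hence $0<\limsup_{x\to0}|x||u|<\infty$ and $u\notin L^n$. Since $|u|^2+|\nabla u|+|p|=O(|x|^{-2})$ and $n>4$, the field $u$ is a weak solution and satisfies the energy equality. By \eqref{field} and \eqref{bound},
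\begin{equation}\label{small}
|u|\le C_0\sqrt m/|x'|,\qquad\mbox{with $C_0$ independent of $n$.}
\end{equation}

Let $v$ be any Leray solution with this force, and let $w=v-u$. Hardy's inequality in $x'\in\bR^m$ gives
\begin{equation}\label{hardy}
\big\|\xi/|x'|\big\|_{L^2}\le\frac2{m-2}\|\nabla\xi\|_{L^2},\qquad\xi\in H_0^1(\Omega).
\end{equation}
The equation for $u$ may be tested with $v$, because $(u\cdot\nabla)u\in H^{-1}$. The equation for $v$ may be tested with $u^r=\mathcal U[(1-\chi_r)\chi_{r_0}\vp]$. Indeed, this field is smooth, divergence-free and zero on the boundary, so it is a limit in $W^{1,n}$ of divergence-free fields in $C_c^\infty(\Omega)$ \cite[Chapter III]{Ga}. As $r\to0$, $u^r\to u$ pointwise and in $H^1$, and $|u^r|\le C/|x'|$. By \eqref{hardy} and dominated convergence, the equation for $v$ may be tested with $u$.

Combining these two identities with the two energy relations, we obtain
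$$\int|\nabla w|^2\le\int(w\cdot\nabla)w\cdot u\le\frac{2C_0\sqrt m}{m-2}\int|\nabla w|^2,$$
where we have used \eqref{small} and \eqref{hardy}. For large $n$ this forces $w=0$. So $u$ is the only Leray solution.

Finally, a weak solution in $L^n\subset L^4$ satisfies the energy equality. It would therefore equal $u$, which is not in $L^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
Choose $\rho_0$ such that $H$ vanishes near $\rho_0$. Let $D^i$ and, for large $i$, $\Omega_i$ be obtained from $D_n$ and $\Omega$ by replacing $H$ with $0$ on $\rho<\ell^i\rho_0$. These domains are smooth and uniformly Lipschitz, and $\ell^{-1}D^i=D^{i-1}$.

Take $f$ from Theorem \ref{main}(ii). Suppose that $u_i$ is bounded in $L^n$ along a subsequence. Then it satisfies the energy equality, and a weak limit is a weak solution in $\Omega$ that lies in $L^n$. This is impossible.

It remains to check that \eqref{holder} is uniform. Consider homogeneous Stokes solutions in $D^i\cap B_1$ that vanish on $\partial D^i\cap B_1$ and have Dirichlet integral one. A subsequence converges weakly to an element of $\mathcal H$, and smoothly near $\partial B_{1/2}$. By the energy identity it converges strongly in $H^1(B_{1/2})$. So by \eqref{decay} there are a power $\vartheta$ of $\ell$ and an $i_0$ such that, for $i\ge i_0$, all such solutions satisfy
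$$\int_{D^i\cap B_\vartheta}|\nabla v|^2\le\vartheta^{n-2+\beta}\int_{D^i\cap B_1}|\nabla v|^2.$$
Rescale and iterate until the index drops below $i_0$. This leaves one of finitely many smooth domains, on which the classical decay estimates apply. Thus \eqref{decay} holds on $D^i$ with $\beta/2$ in place of $\beta$, uniformly in $i$. The proof of Theorem \ref{main}(i) now gives \eqref{holder} with uniform constants.
\end{proof}

\end{document}
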